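\documentclass[10pt, letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\alg}{\mathcal{A}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\fillvol}{\operatorname{Fillvol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cur}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fr}[1]{\|#1\|_{\mathrm{fr}}}

\begin{document}

\title[Hausdorff measure and lower semicontinuous volumes]{Lower semicontinuous volumes on integral currents are superexponentially far from Hausdorff measure}
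\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Wenger's compactness theorem produces flat limits of integral currents with bounded diameter and volume. To use it in variational problems one needs a notion of volume which is lower semicontinuous along such sequences. We show that no such notion of $k$-dimensional volume is comparable to Hausdorff measure up to a factor $C^k$. The best factor of comparison lies between $(\log k)^{(1/4-o(1))k}$ and $(C\log k)^k$. In particular, Busemann's convexity conjecture fails in high dimensions, and so does its isomorphic version. The same holds for the Holmes--Thompson volume and for Gromov's mass.
\end{abstract}

\maketitle

\section{Introduction}

Wenger proved in \cite{Wenger} that a sequence of $k$-dimensional integral currents with bounded diameter, mass and boundary mass has a subsequence which converges in the flat distance, after isometric embedding into a common metric space. This is the compactness theorem for the intrinsic flat distance of \cite{SW}. The direct method needs a second ingredient, namely lower semicontinuity of volume. The mass of Ambrosio--Kirchheim has this property by construction. The canonical volume of a metric space, however, is the Hausdorff measure $\hm^k$, and the two can differ by a factor of order $k^{k/2}$ up to exponential terms. Whether $\hm^k$ is lower semicontinuous is a problem about normed spaces, see \cite[Appendix C]{AK}. It is equivalent to Busemann's conjecture that the $k$-dimensional Hausdorff area density of a normed space $X$ extends to a convex function on $\Lambda^kX$, see \cite[Problem 7.7.1]{Thompson} and \cite{BI04,BI12}.

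There is also a much weaker, isomorphic form of the problem. In high dimensions one usually regards two volumes as equivalent if they agree up to a factor $C^k$, with $C$ independent of $k$. For example, Hausdorff measure and the Holmes--Thompson volume are equivalent by the inequalities of Blaschke--Santal\'o and Bourgain--Milman \cite{BM}. Is some volume in this equivalence class lower semicontinuous? We show that the answer is no, and we determine the order of the obstruction up to the value of an exponent. We begin with a special case. Here $\M_{\hm}(T)$ denotes the Hausdorff measure of an integral current $T$, counted with multiplicity.

\begin{thm}\label{thm:special}
Let $0<a<1/4$ and let $k$ be sufficiently large. There exist a $k$-dimensional parallelepiped $D$ in the standard isometric copy of $\ell_1^k$ in $\ell_\infty^{2^k}$, an integer $Q\geq1$, and a polyhedral integral current $T$ with $\partial T=Q\,\partial\cur{D}$ such that
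\[
\M_{\hm}(T)\leq(\log k)^{-ak}\,\M_{\hm}(Q\cur{D}).
\]
\end{thm}

The general result concerns all definitions of volume at once. A \emph{$k$-volume} $\mu$ assigns a Haar measure $\mu_V$ to every $k$-dimensional normed space $V$. It is required to give Lebesgue measure on Euclidean spaces, and linear $1$-Lipschitz maps must not increase it; see \cite{APT}. Every $k$-volume induces a mass $\M_\mu$ on integral currents. We call $\mu$ \emph{lower semicontinuous} if, in every finite-dimensional normed space, $\M_\mu$ is lower semicontinuous along flat convergent sequences with bounded supports, mass and boundary mass. Lower semicontinuity in the setting of Wenger's theorem implies this property. Let $\omega_k$ be the volume of the Euclidean unit ball and put
\[
\beta(\mu):=\omega_k^{-1}\,\mu_{\ell_\infty^k}\big([-1,1]^k\big).
\]
Thus $\beta(\mu)$ is the ratio of $\mu$ to $\hm^k$ on $\ell_\infty^k$. Our main result is the following.

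\begin{thm}\label{thm:main}
For every $0<a<1/4$ there is $k_0$ with the following property. Let $k\geq k_0$ and let $\mu$ be a $k$-volume. Then there exist a finite-dimensional normed space $X$, a $k$-dimensional parallelepiped $D\subset X$, an integer $Q\geq1$, and polyhedral integral currents $T_n$ in $X$, with uniformly bounded supports and masses, such that
\[
\partial T_n=Q\,\partial\cur{D},\qquad \fillvol(T_n-Q\cur{D})\to0,
\]
and
\[
\M_\mu(T_n)\leq\beta(\mu)\,(\log k)^{-ak}\,\M_\mu(Q\cur{D})\quad\text{for all $n$.}
\]
In particular, every lower semicontinuous $k$-volume satisfies $\beta(\mu)\geq(\log k)^{ak}$.
\end{thm}

Hausdorff measure has $\beta=1$. The Holmes--Thompson volume has $\beta\leq1$. Gromov's mass \cite{Gromov}, which is not the mass$^*$ used in \cite{AK}, has $\beta\leq e^k$, because some $k\times k$ sign matrix has determinant at least $\sqrt{k!}$. Hence, for fixed $C$ and large $k$, no volume within a factor $C^k$ of one of these three is lower semicontinuous.

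Our second theorem shows that a power of $\log k$ per dimension is the correct order.

\begin{thm}\label{thm:upper}
There is an absolute constant $C$ such that for every $k\geq2$ some lower semicontinuous $k$-volume $\mu$ satisfies
\[
\hm^k\leq\mu_V\leq(C\log k)^k\,\hm^k
\]
on every $k$-dimensional normed space $V$.
\end{thm}

We do not determine the optimal exponent of $\log k$. We also stress that the multiplicity $Q$ in our examples is large. This suffices for the questions of convexity and lower semicontinuity. It does not decide whether a flat disc of multiplicity one minimizes Hausdorff measure.

\bigskip

Busemann \cite{Busemann} proved his conjecture in codimension one, and Burago--Ivanov \cite{BI12} proved it for $k=2$. Vasilyev \cite{Vasilyev} treated a codimension two case in complex normed spaces and showed that the stronger property of total convexity can fail for $k=2$. Applications to Plateau's problem are given in \cite{DPV}. The Holmes--Thompson density fails to be convex already for $k=2$ by \cite{BES}, but such an example gives no information on the isomorphic problem. Other convex or lower semicontinuous volumes were studied by Ivanov \cite{Ivanov} and Bernig \cite{Bernig}. The passage from linear relations between $k$-vectors to surfaces, which we use as a black box, is due to Burago--Ivanov \cite{BI04}; see also \cite{DLY}. Theorem~\ref{thm:upper} is a short application of the $\ell$-position \cite{Lewis,FTJ,Pisier}.

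The main work is to write a Euclidean $k$-plane in $\ell_\infty$ as a linear combination of planes which contain large cubes, with small coefficients. The rough idea is as follows. The indicator function of a half-space at distance $\lambda$ from the origin has a Gaussian linear part about $\lambda$ times as large as its mean. This suggests a gain of a factor $\lambda$. To obtain cubes, however, the half-spaces must be made essentially disjoint, and this destroys the linear identities. We restore them by using a Poisson process of half-spaces with a scale invariant intensity, and by inverting the remaining error in a Banach algebra. The normals of the half-spaces are then eliminated by a Pfaffian identity and the three lines theorem. The algebra is a version of Varopoulos' tensor algebra \cite{Varopoulos}. Correcting a rounding scheme by an inversion is in the spirit of Krivine \cite{Krivine}, and the choice of intensity was suggested by Ruelle's cascades \cite{Ruelle}.

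\section{Preliminaries}\label{sec:prelim}

Throughout, $C$ denotes an absolute constant which may change from line to line. Several norms below are gauges of absolutely convex hulls of compact sets in finite-dimensional spaces. For such norms the defining infimum is attained, and the norm of an integral is at most the integral of the norm.

\subsection{Volumes and polyhedral currents}
Let $X$ be a finite-dimensional normed space and $\mu$ a $k$-volume. For a simple $k$-vector $\zeta=v_1\wedge\dots\wedge v_k$, let $\mu(\zeta)$ be the volume of the parallelepiped spanned by the $v_i$, measured in their span. By monotonicity, this density is continuous. Fix an auxiliary Euclidean structure on $X$. If an integral current $T$ has unit orientation $\vec T$ and Euclidean mass measure $\|T\|$, then
\[
\M_\mu(T):=\int\mu(\vec T)\,d\|T\|.
\]
This does not depend on the Euclidean structure. For Hausdorff measure we write $\hm(\zeta)$ and $\M_\hm$. Recall that $\hm^k$ gives measure $\omega_k$ to the unit ball of every $k$-dimensional normed space. The filling volume of a $k$-cycle is the infimal mass of an integral $(k+1)$-current which it bounds.

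We use the following theorem of Burago--Ivanov \cite{BI04}, in the form given in \cite[Theorem 1.5]{DLY}. Let $m$ be a finite positive measure on the unit simple $k$-vectors such that $\int\zeta\,dm(\zeta)$ is a unit simple $k$-vector $P$. Let $D$ be a unit cube oriented by $P$. Then there are real polyhedral chains $A_i$ with $\partial A_i=\partial\cur D$ such that the images of $\|A_i\|$ under $\vec A_i$ converge weakly to $m$.

\begin{prop}\label{prop:realize}
Let $P=\sum_r\alpha_r\zeta_r$ be a finite real linear relation between simple $k$-vectors in $X$, and suppose that $\sum_r|\alpha_r|\mu(\zeta_r)<\eta\,\mu(P)$. Then there are a parallelepiped $D$ parallel to $P$, an integer $Q\geq1$, and polyhedral integral currents $T_n$ with uniformly bounded supports and masses such that
\[
\partial T_n=Q\,\partial\cur D,\qquad \fillvol(T_n-Q\cur D)\to0,\qquad \M_\mu(T_n)\leq\eta\,\M_\mu(Q\cur D).
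\]
\end{prop}

\begin{proof}
We may assume that $P$ has unit length and, after changing orientations, that all $\alpha_r$ are positive. The theorem just quoted gives a real polyhedral chain $A$ with $\partial A=\partial\cur D$ and $\M_\mu(A)<\eta\M_\mu(\cur D)$. Choose a finite simplicial complex in which $A$ and $\cur D$ are chains. In this complex, $\partial A=\partial\cur D$ is a linear system with integer coefficients. We may therefore perturb $A$ to have rational coefficients. Choose $Q$ so that $T:=QA$ is integral.

Divide $D$ into $n^k$ translates of $n^{-1}D$ and let $T_n$ be the sum of the corresponding translates of $n^{-1}T$. Then $\partial T_n=Q\,\partial\cur D$ and $\M_\mu(T_n)\leq\M_\mu(T)$. Moreover, $\fillvol(T_n-Q\cur D)\leq n^{-1}\fillvol(T-Q\cur D)$.
\end{proof}

\subsection{An algebra of multipliers}
Let $S$ be a finite set and $j\geq1$. For $u\colon S\to\C$ put
\[
u^{\otimes j}(\theta_1,\dots,\theta_j):=\prod_{i=1}^ju(\theta_i),\qquad
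\av{u}(\theta_1,\dots,\theta_j):=\frac1j\sum_{i=1}^ju(\theta_i).
\]
Let $\alg_j$ be the algebra of symmetric functions $S^j\to\C$, with pointwise multiplication and the norm
\[
\|h\|:=\inf\Big\{\sum_r|\alpha_r|:\ h=\sum_r\alpha_ru_r^{\otimes j},\ \|u_r\|_\infty\leq1\Big\}.
\]
The norm is finite by polarization and dominates the supremum norm. Thus $\alg_j$ is a commutative Banach algebra with $\|1\|=1$.

\begin{lem}\label{lem:alg}
Let $g,g_1,\dots,g_n\colon S\to\C$.
\begin{enumerate}
\item If $\re g\geq0$, then $\|e^{-\av g}\|\leq1$.
\item $\|\av g\|\leq e\|g\|_\infty$.
\item If $\|g_r\|_\infty\leq B$ for all $r$, then
\[
\Big\|j^{-n}\sum_{i_1,\dots,i_n\ \mathrm{distinct}}\ \prod_{r=1}^ng_r(\theta_{i_r})-\prod_{r=1}^n\av{g_r}\Big\|\leq\frac{(enB)^n}{j}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $e^{-\av g}=(e^{-g/j})^{\otimes j}$. If $\|g\|_\infty=1$ and $|z|=1$, then $\|e^{z\av g}\|\leq e$ by (1), and Cauchy's formula gives (2).

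By M\"obius inversion, the normalized sum in (3) equals
\[
\sum_\pi m(\pi)\,j^{|\pi|-n}\prod_{I\in\pi}\Big\langle\prod_{r\in I}g_r\Big\rangle.
\]
Here $\pi$ runs over the partitions of $\{1,\dots,n\}$, and $\sum_\pi|m(\pi)|=n!$. The partition into singletons contributes $\prod_r\av{g_r}$. All other terms contain a factor $1/j$, and (2) applies to them.
\end{proof}

\section{A decomposition theorem for the determinant}\label{sec:decomp}

From now on, $S$ is a finite subset of the Euclidean unit sphere in $\R^k$. We identify $k$-vectors in $\ell_\infty(S)$ with alternating functions on $S^k$ by
\[
(f_1\wedge\dots\wedge f_k)(\theta_1,\dots,\theta_k)=\det\big(f_r(\theta_i)\big)_{r,i}.
\]
Let $x_1,\dots,x_k\in\ell_\infty(S)$ be the coordinate functions and put $P_S:=x_1\wedge\dots\wedge x_k$. As a function on $S^k$, this is the determinant.

\begin{defn}
A $k$-vector in $\ell_\infty(S)$ is called \emph{cubical} if it has the form $f_1\wedge\dots\wedge f_k$ with real functions satisfying $\sum_r|f_r(\theta)|\leq1$ for all $\theta\in S$.
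\end{defn}

The condition says that the map $\ell_\infty^k\to\ell_\infty(S)$, $z\mapsto\sum z_rf_r$, is $1$-Lipschitz. This section is devoted to the following result.

\begin{thm}\label{thm:decomp}
For every $0<a<1/4$ there is $k_0$ such that the following holds for $k\geq k_0$ and every finite subset $S$ of the unit sphere in $\R^k$. There are finitely many cubical $k$-vectors $\zeta_r$ and real numbers $\alpha_r$ with
\[
P_S=\sum_r\alpha_r\zeta_r\qquad\text{and}\qquad\sum_r|\alpha_r|\leq\Big(\frac{\sqrt k}{(\log k)^a}\Big)^k.
\]
\end{thm}

\subsection{Two analytic lemmas}
The first lemma replaces Markov's inequality in the algebra $\alg_j$.

\begin{lem}\label{lem:julia}
Let $F$ be an entire function with values in a complex Banach algebra with $\|1\|=1$. Suppose that $\|F(z)\|\leq1$ for $\re z\geq0$, that $F(0)=1$, and that $F'(0)=-p\cdot1$ with $p>0$. Then for all $x>0$
\[
\|1-F(x)\|+\|xF'(x)\|\leq C\min\{1,px\}.
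\]
\end{lem}

\begin{proof}
Let $\sigma$ be a linear functional with $\|\sigma\|=\sigma(1)=1$, and put $f:=1-\sigma\circ F$. Then $f$ maps the open right half-plane to itself, $f(0)=0$, and $f'(0)=p$. For $\re z>0$ and $x>0$, the Schwarz--Pick lemma gives
\[
\frac{\re f(z)\,\re f(x)}{|f(z)+\overline{f(x)}|^2}\geq\frac{x\re z}{|z+x|^2}.
\]
Dividing by $x$ and letting $x\to0$, we obtain
\[
|f(z)|\leq\frac{|f(z)|^2}{\re f(z)}\leq\frac{p|z|^2}{\re z}.
\]
By the theorem of Bohnenblust--Karlin \cite{BK}, every element $h$ of the algebra satisfies $\|h\|\leq e\sup_\sigma|\sigma(h)|$, with $\sigma$ as above. Hence
\[
\|1-F(z)\|\leq\min\{2,\ ep|z|^2/\re z\}.
\]
Cauchy's estimate on the circle $|z-x|=x/2$ now bounds $xF'(x)$.
\end{proof}

The second lemma expresses a wedge product of simple $2$-vectors through products of bounded scalar functions.

\begin{lem}\label{lem:pfaffian}
Let $k=2m$ and let $B$ be a finite set of simple $2$-vectors in $\R^k$ of Euclidean norm at most one. Define $\Delta\colon B^m\to\Lambda^k\R^k=\R$ by $\Delta(b_1,\dots,b_m):=b_1\wedge\dots\wedge b_m$. Then there is a finite decomposition
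\[
\Delta(b_1,\dots,b_m)=\sum_l\alpha_l\prod_{r=1}^mg_{l,r}(b_r)
\]
with $g_{l,r}\colon B\to\C$, $|g_{l,r}|\leq1$ and $\sum_l|\alpha_l|\leq(3\sqrt k)^m$.
\end{lem}

\begin{proof}
For a function $h$ on $B^m$, let $\|h\|_\pi$ be the least value of $\sum|\alpha_l|$ over all decompositions of $h$ of this form. This norm is submultiplicative. We may assume that $\Delta\neq0$.

Let $J$ be a standard Gaussian element of $\Lambda^2\R^k$, and let $\Pf J=J^{\wedge m}/m!$ be its Pfaffian. For $\re\tau\geq0$ put
\[
h_\tau(b_1,\dots,b_m):=\E\prod_{r=1}^m\exp\big(-\tau(J\cdot b_r)^2/2\big).
\]
Then $\|h_\tau\|_\pi\leq1$. The map $\tau\mapsto h_\tau$ is continuous on the closed half-plane and holomorphic in its interior. We have $h_0=1$, and the right derivative at $0$ is $-\frac12\sum_r|b_r|^2$, which has norm at most $m/2$.

For real $\tau\geq1$ let $\Phi_\tau(y):=\int_0^ye^{-\tau v^2/2}\,dv$, so that $|\Phi_\tau|\leq\sqrt{\pi/2}$. Each monomial of $\Pf J$ is a product of distinct coordinates of $J$. Gaussian integration by parts therefore gives $\E[\Pf J\cdot f(J)]=\E[\Pf(\nabla)f(J)]$ for smooth $f$ with bounded derivatives. On functions of the variables $y_r=J\cdot b_r$ we have $\nabla=\sum_rb_r\partial_{y_r}$. Since $b_r\wedge b_r=0$, it follows that $\Pf(\nabla)=\Delta\cdot\partial_{y_1}\cdots\partial_{y_m}$. Consequently
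\[
\Delta\,h_\tau=\E\Big[\Pf J\prod_{r=1}^m\Phi_\tau(J\cdot b_r)\Big].
\]
As $\E(\Pf J)^2=(k-1)!!\leq k^m$, we obtain
\[
\|\Delta h_\tau\|_\pi\leq A:=(\pi k/2)^{m/2}\qquad\text{for all real }\tau\geq1.
\]

Choose a functional $\sigma$ of norm one with $\sigma(\Delta)=\|\Delta\|_\pi$, and put $Z(\tau):=\sigma(\Delta h_\tau)$. The sine function maps the strip $0\leq\re w\leq\pi/2$ into the closed right half-plane, and it maps the line $\re w=\pi/2$ to $[1,\infty)$. The three lines theorem applied to $Z(\sin w)$ gives
\[
\|\Delta\|_\pi\Big(1-\frac{mx}{2}-o(x)\Big)\leq|Z(\sin x)|\leq\|\Delta\|_\pi^{1-2x/\pi}A^{2x/\pi}\qquad\text{as }x\searrow0.
\]
Comparing the terms of first order in $x$ yields $\|\Delta\|_\pi\leq e^{\pi m/4}A\leq(3\sqrt k)^m$.
\end{proof}

\subsection{Frames}
We construct the decomposition a few dimensions at a time, by means of the following intermediate objects. Let $j=2m\leq k$ be even. A \emph{frame} of length $m$ consists of functions $\psi_r,\chi_r\colon S\to\C$ and maps $w_r$ from $S$ to the closed unit ball of $\R^k$, for $1\leq r\leq m$, such that $\sum_r(|\psi_r|+|\chi_r|)\leq1$ on $S$. Put
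\[
\Omega_r(\theta,\theta'):=\psi_r(\theta)\,\chi_r(\theta')\;w_r(\theta')\wedge\theta'\in\Lambda^2\C^k.
\]
The frame determines the alternating function $R\colon S^j\to\Lambda^j\C^k$ given by
\begin{equation}\label{eq:frame}
R(\theta_1,\dots,\theta_j):=\sum_{\pi}\sgn\pi\bigwedge_{r=1}^m\Omega_r(\theta_{\pi(2r-1)},\theta_{\pi(2r)}),
\end{equation}
where $\pi$ runs over the permutations of $\{1,\dots,j\}$.

For $F\colon S^j\to\Lambda^j\C^k$, let $\fr F\in[0,\infty]$ be the infimum of $\sum|\alpha_l|$ over all representations $F=\sum\alpha_lR_l$ with $\alpha_l\in\C$ and $R_l$ of the form \eqref{eq:frame}. Multiplying all $\psi_r$ and $\chi_r$ by a function $u$ multiplies $R$ by $u^{\otimes j}$. Hence
\begin{equation}\label{eq:module}
\fr{hF}\leq\|h\|\,\fr F\qquad\text{for }h\in\alg_j.
\end{equation}
Our aim is to estimate
\[
c_j:=\fr{W_j},\qquad\text{where }W_j(\theta_1,\dots,\theta_j):=\theta_1\wedge\dots\wedge\theta_j.
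\]
We set $c_0:=1$.

Let $2q\leq j$. The letter $\iota$ will denote a tuple $(i_1,i_1',\dots,i_q,i_q')$ of distinct indices in $\{1,\dots,j\}$. The remaining indices, written $l\notin\iota$, are always taken in increasing order. We write $\sgn\iota$ for the sign of the resulting permutation.

\begin{lem}\label{lem:concat}
Let $(\psi_r,\chi_r,w_r)_{r\leq q}$ be a frame, and let $u\colon S\to\C$ satisfy
\[
\sum_{r=1}^q(|\psi_r|+|\chi_r|)+|u|\leq1.
\]
Then the function
\begin{equation}\label{eq:concat}
F(\theta_1,\dots,\theta_j):=\sum_\iota\sgn\iota\ \bigwedge_{r=1}^q\Omega_r(\theta_{i_r},\theta_{i_r'})\wedge\bigwedge_{l\notin\iota}u(\theta_l)\theta_l
\end{equation}
satisfies $\fr F\leq c_{j-2q}$. Moreover, $c_j\leq15k\,c_{j-2}$ for all even $2\leq j\leq k$.
\end{lem}

\begin{proof}
Take a frame of length $j/2-q$ with associated function $R'$. Multiply its scalar functions by $u$ and append it to the given frame. The result is a frame of length $j/2$. Its associated function is \eqref{eq:concat} with $\bigwedge_{l\notin\iota}\theta_l$ replaced by $R'((\theta_l)_{l\notin\iota})$. The first claim follows by linearity.

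For the second claim take $q=1$, $\psi_1=x_i/j$, $\chi_1=1/j$, $w_1=e_i$ and $u=1-2/j$. The sum of the resulting functions $F$ over $i=1,\dots,k$ is
\[
(1-1/j)(1-2/j)^{j-2}\,W_j,
\]
with the convention $0^0=1$. The coefficient is at least $1/(2e^2)\geq1/15$.
\end{proof}

\subsection{Controlling a random family of half-spaces}
Fix $0<b<1/2$ and put
\[
\lambda:=(\log k)^b,\qquad q:=\lceil\log\log k\rceil,\qquad L:=100\lambda^2q.
\]
Note that $Lq=o(\log k)$. In this subsection and the next, $k$ is assumed to be large in terms of $b$ alone. All estimates are uniform in $S$ and $j$.

Fix a smooth non-decreasing function $\varphi\colon\R\to[0,1]$ with $\varphi=0$ on $(-\infty,0]$, $\varphi=1$ on $[1,\infty)$, and $\varphi'\leq2$. For $(s,t)\in\R^2$ and $\xi\in\R^k$, define functions on $S$ by
\begin{equation}\label{eq:g}
g(\theta):=e^s\varphi(\xi\cdot\theta-t/\lambda),\qquad\dot g(\theta):=e^s\varphi'(\xi\cdot\theta-t/\lambda).
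\end{equation}
The vector $\xi$ will be standard Gaussian. Let $\nu$ be the measure $e^{t-s/2}\,ds\,dt$ on the square $[-L,L]^2$. Define elements of $\alg_j$ by
\[
U(s,t):=\E\big[1-e^{-\av g}\big],\qquad Y:=\int U\,d\nu,\qquad\dot Y:=\int\E\big[\av g\av{\dot g}e^{-\av g}\big]\,d\nu.
\]
The gain in Theorem~\ref{thm:decomp} comes from the factor $\lambda$ in part (3) of the next lemma.

\begin{lem}\label{lem:Y}
There is an absolute constant $\gamma>0$ such that:
\begin{enumerate}
\item $\|Y\|\leq e^{9\lambda^2}$;
\item $\|e^{-NY}\|\leq e^{-\gamma N}$ for all $N\geq0$;
\item $\|\frac2\lambda\dot Y-Y\|\leq e^{9\lambda^2-L/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $|\theta|=1$, the number $p(t):=\E\,\varphi(\xi\cdot\theta-t/\lambda)$ does not depend on $\theta\in S$. For fixed $t$, the function $F(z):=\E\exp(-ze^{-s}\av g)$ does not depend on $s$. By Lemma~\ref{lem:alg} it satisfies the hypotheses of Lemma~\ref{lem:julia} with $p=p(t)$. As $U=1-F(e^s)$, we obtain
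\[
\|U\|+\|\partial_sU\|\leq C\min\{1,e^sp(t)\}\leq Cp(t)^{1/4}e^{s/2-|s|/4}.
\]
For $t\geq0$ the exponential Markov inequality gives $p(t)\leq e^{32\lambda^2-8t}$, and for $t\leq0$ we use $p(t)\leq1$. Hence
\begin{equation}\label{eq:decay}
\big(\|U\|+\|\partial_sU\|\big)e^{t-s/2}\leq Ce^{8\lambda^2-|t|-|s|/4}.
\end{equation}
This proves (1).

To prove (3), put
\[
G:=U-\partial_sU=\E\big[1-e^{-\av g}-\av ge^{-\av g}\big].
\]
Since $\partial_tg=-\dot g/\lambda$, we have $\E[\av g\av{\dot g}e^{-\av g}]=-\lambda\,\partial_tG$. We integrate by parts, first in $t$ and then in $s$. Up to boundary terms this gives
\[
\lambda^{-1}\dot Y=\int G\,d\nu=Y-\int\partial_sU\,d\nu=\tfrac12Y.
\]
By \eqref{eq:decay}, the boundary terms have norm at most $Ce^{8\lambda^2-L/4}$.

We turn to (2). For every Borel subset $E$ of the square,
\begin{equation}\label{eq:contr}
\Big\|\exp\Big(-N\int_EU\,d\nu\Big)\Big\|\leq e^{-N\nu(E)}\exp\Big(N\int_E\|\E e^{-\av g}\|\,d\nu\Big)\leq1.
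\end{equation}
On $E_0:=[-9,-8]\times[0,1]$ we have $p(t)\geq\mathbb P(\xi\cdot\theta\geq2)\geq1/50$. There the exponential series and Lemma~\ref{lem:alg} give
\[
\|U-e^sp(t)\cdot1\|\leq e^{2s+2}\leq\tfrac12e^sp(t).
\]
Thus $\int_{E_0}U\,d\nu=y\cdot1+h$ with $\|h\|\leq y/2$, where the real number $y$ is bounded below by an absolute constant $2\gamma>0$. It follows that $\|\exp(-N\int_{E_0}U\,d\nu)\|\leq e^{-\gamma N}$. Multiplying with \eqref{eq:contr} for the complement of $E_0$ proves (2).
\end{proof}

The function $Y$ is far from constant on $S^j$. We remove this dependence by integrating over the intensity. Put
\[
N_0:=e^{-10\lambda^2},\qquad N_1:=\lambda^3,\qquad\kappa:=\frac{(q-1)!}{q^q}.
\]
Then $\log(N_1/N_0)\leq11\lambda^2$ and $\kappa\geq e^{-q}/q$.

\begin{lem}\label{lem:integral}
We have
\[
\Big\|\int_{N_0}^{N_1}\Big(\frac2\lambda N\dot Ye^{-NY}\Big)^q\,\frac{dN}N-\kappa\cdot1\Big\|\leq\frac\kappa3.
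\]
\end{lem}

\begin{proof}
The function $Y$ is real, and it is positive by Lemma~\ref{lem:Y}(2). Therefore
\[
\int_0^\infty(NYe^{-NY})^q\,\frac{dN}N=\kappa
\]
at every point of $S^j$. By Lemma~\ref{lem:Y} we have $\|NYe^{-NY}\|\leq Ne^{9\lambda^2-\gamma N}$. For large $k$ this is at most $(10e)^{-1}N/N_0$ when $N\leq N_0$, and at most $(10e)^{-1}N_1/N$ when $N\geq N_1$. Hence each of the integrals over $(0,N_0)$ and $(N_1,\infty)$ has norm at most $(10e)^{-q}/q\leq\kappa/10$.

On $[N_0,N_1]$, replacing $Y^q$ by $(2\dot Y/\lambda)^q$ changes the integrand in norm by at most
\[
N_1^q\,q\,(2e^{9\lambda^2})^{q-1}e^{9\lambda^2-L/4}\leq e^{-15\lambda^2q}.
\]
This changes the integral by at most $\kappa/10$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:decomp}}
The following proposition is the inductive step.

\begin{prop}\label{prop:step}
For every even $j$ with $\sqrt k\leq j\leq k$,
\[
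c_j\leq\big(C\sqrt k/\lambda\big)^q\,c_{j-2q}.
\]
\end{prop}

\begin{proof}
Fix $N\in[N_0,N_1]$. Let $\Pi_1,\dots,\Pi_q$ be independent Poisson processes on $[-L,L]^2$ with intensity $N\nu$. The expected number of points of each is at most $e^{2L}=k^{o(1)}$. Attach to every point $y$ an independent standard Gaussian vector $\xi_y\in\R^k$, and let $g_y$ and $\dot g_y$ be the corresponding functions \eqref{eq:g}. Put
\[
A_r:=\sum_{y\in\Pi_r}g_y,\qquad V_r:=\sum_{y\in\Pi_r}g_y\xi_y,\qquad\rho_r:=\sqrt k+\sum_{y\in\Pi_r}\big(|\xi_y|-\sqrt k\big)_+.
\]
Then $|V_r|\leq\rho_rA_r$ on $S$. Since $\E\big||\xi|-\sqrt k\big|\leq\sqrt2$, we have $\E\rho_r\leq2\sqrt k$.

Define
\[
Z:=\frac1j\sum_{r=1}^qA_r,\qquad u:=e^{-Z},\qquad\psi_r:=\chi_r:=\frac{A_ru}{2j},\qquad w_r:=\frac{V_r}{\rho_rA_r},
\]
with $w_r:=0$ where $A_r=0$. Then $\sum_r(\psi_r+\chi_r)+u=(1+Z)e^{-Z}\leq1$. Let $F$ be the random function \eqref{eq:concat} and put $F_N:=\E[4^q\rho_1\cdots\rho_qF]$. By Lemma~\ref{lem:concat},
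\begin{equation}\label{eq:cost}
\fr{F_N}\leq(8\sqrt k)^q\,c_{j-2q}.
\end{equation}

We next compute $F_N$. Each summand of \eqref{eq:concat} contains the factor $u^{\otimes j}=\prod_re^{-\av{A_r}}$. By independence of the processes,
\[
F_N=j^{-2q}\sum_\iota\sgn\iota\ \bigwedge_{r=1}^q\big(v_r(\iota)\wedge\theta_{i_r'}\big)\wedge\bigwedge_{l\notin\iota}\theta_l,
\]
where
\[
v_r(\iota):=\E\big[A_r(\theta_{i_r})\,V_r(\theta_{i_r'})\,e^{-\av{A_r}}\big]\in\R^k.
\]
Condition on the points of $\Pi_r$ and integrate by parts in $\xi_y$. The gradient of $g_y(\theta)$ with respect to $\xi_y$ is $\dot g_y(\theta)\theta$. Writing $i=i_r$ and $i'=i_r'$, we obtain
\[
\begin{split}
v_r(\iota)=\E\sum_{y\in\Pi_r}e^{-\av{A_r}}\Big[&\dot g_y(\theta_i)g_y(\theta_{i'})\,\theta_i+A_r(\theta_i)\dot g_y(\theta_{i'})\,\theta_{i'}\\
&-\frac1jA_r(\theta_i)g_y(\theta_{i'})\sum_{l=1}^j\dot g_y(\theta_l)\,\theta_l\Big].
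\end{split}
\]
Only the multiples of $\theta_{i_1},\dots,\theta_{i_q}$ survive in the wedge product. Hence $F_N=H_NW_j$, where $H_N\in\alg_j$ is given by
\[
H_N:=\E\sum_{y_1\in\Pi_1,\dots,y_q\in\Pi_q}j^{-2q}\sum_\iota\ \det\Gamma\cdot\prod_{r=1}^qe^{-\av{A_r}}g_{y_r}(\theta_{i_r'}),
\]
and $\Gamma$ is the $q\times q$ matrix with entries
\[
\Gamma_{rr'}:=\Big(\delta_{rr'}-\frac1jA_r(\theta_{i_r})\Big)\,\dot g_{y_r}(\theta_{i_{r'}}).
\]

Expand $\det\Gamma$. It is the sum of $\prod_r\dot g_{y_r}(\theta_{i_r})$ and at most $2^qq!$ further terms, each of which contains a factor $1/j$. Apart from the powers of $1/j$, every term is a product of functions of the single variables $\theta_{i_1},\dots,\theta_{i_q}$. If $n$ denotes the total number of points of the $q$ processes, then these functions, as well as the $g_y$, are bounded by $B:=2(1+n)e^{2L}$. There are at most $n^q$ choices of $(y_1,\dots,y_q)$. Lemma~\ref{lem:alg} therefore gives
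\[
\Big\|H_N-\E\prod_{r=1}^q\sum_{y\in\Pi_r}\av{g_y}\av{\dot g_y}e^{-\av{A_r}}\Big\|\leq\frac{\E(CqB)^{3q}}j.
\]
The variable $n$ is Poisson with mean at most $qe^{2L}$, so $\E(1+n)^{3q}\leq(1+qe^{2L}+3q)^{3q}$. Thus the right-hand side is at most $e^{CLq}/j\leq k^{-1/3}$.

By Mecke's formula and the formula for the Laplace functional of a Poisson process \cite{LP}, applied at each point of $S^j$,
\[
\E\sum_{y\in\Pi_r}\av{g_y}\av{\dot g_y}e^{-\av{A_r}}=N\dot Ye^{-NY}.
\]
We conclude that
\[
\|H_N-(N\dot Ye^{-NY})^q\|\leq k^{-1/3}.
\]

Now put $H:=\int_{N_0}^{N_1}H_N\,dN/N$. Since $\kappa\geq k^{-o(1)}$, Lemma~\ref{lem:integral} gives
\[
\|(2/\lambda)^qH-\kappa\cdot1\|\leq\frac\kappa3+11\lambda^2k^{-1/3}\leq\frac\kappa2.
\]
By the Neumann series, $H$ is invertible in $\alg_j$ and $\|H^{-1}\|\leq2(2/\lambda)^q/\kappa$. We have
\[
W_j=H^{-1}\int_{N_0}^{N_1}F_N\,\frac{dN}N.
\]
Hence \eqref{eq:module} and \eqref{eq:cost} yield
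\[
c_j\leq22q\lambda^2\big(16e\sqrt k/\lambda\big)^q\,c_{j-2q}.
\]
Since $\lambda^2\leq\log k\leq e^q$, the proposition follows.
\end{proof}

We can now finish the proof of the decomposition theorem.

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
Choose $b$ with $2a<b<1/2$. Suppose first that $k=2m$ is even. Starting from $j=k$, we apply Proposition~\ref{prop:step} until $j<\sqrt k$. For the remaining steps we use the second claim of Lemma~\ref{lem:concat}. These steps contribute at most $(15k)^{\sqrt k}=e^{o(k)}$. Hence
\begin{equation}\label{eq:ck}
c_k\leq\big(C\sqrt k/\lambda\big)^m.
\end{equation}
Under the identification $\Lambda^k\C^k=\C$ we have $W_k=P_S$.

Consider a frame of length $m$ and its function $R$. Apply Lemma~\ref{lem:pfaffian} to the set of all $2$-vectors $b_r(\theta):=w_r(\theta)\wedge\theta$, where $r\leq m$ and $\theta\in S$. Inserting the result in \eqref{eq:frame} gives
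\[
R=\sum_l\alpha_l\ \bigwedge_{r=1}^m\Big(\psi_r\wedge\big(\chi_r\cdot(g_{l,r}\circ b_r)\big)\Big),\qquad\sum_l|\alpha_l|\leq(3\sqrt k)^m.
\]
Each term is a wedge product of $k$ complex functions on $S$ whose absolute values sum to at most one. Splitting each function into its real and imaginary part expresses such a product as a combination of $2^k$ cubical $k$-vectors with coefficients of modulus one. Together with \eqref{eq:ck}, and after taking real parts of the coefficients, this gives a decomposition of $P_S$ into cubical $k$-vectors with
\begin{equation}\label{eq:total}
\sum_r|\alpha_r|\leq\big(C\sqrt k/\sqrt\lambda\big)^k.
\end{equation}

Now let $k$ be odd. Write $\theta=(\theta',x_k(\theta))$ and let $S'$ be the set of the unit vectors $\theta'/|\theta'|$ with $\theta\in S$ and $\theta'\neq0$.  For $f\in\ell_\infty(S')$ put $\tilde f(\theta):=|\theta'|f(\theta'/|\theta'|)$, and $\tilde f(\theta):=0$ if $\theta'=0$. The map $f\mapsto\tilde f$ is linear and sends the coordinate functions to $x_1,\dots,x_{k-1}$. If $\sum_r|f_r|\leq1$, then $2^{-k}\tilde f_1\wedge\dots\wedge\tilde f_{k-1}\wedge x_k$ is cubical. The even case thus gives \eqref{eq:total} for odd $k$ as well, with a larger constant.

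Finally, $\sqrt\lambda=(\log k)^{b/2}$ and $b/2>a$, so the constant in \eqref{eq:total} is absorbed when $k$ is large.
\end{proof}

\section{Proof of the main theorem}

Let $\mu$ be a $k$-volume. If $\zeta=f_1\wedge\dots\wedge f_k$ is cubical, then the parallelepiped spanned by the $f_r$ is the image of $[0,1]^k\subset\ell_\infty^k$ under a linear $1$-Lipschitz map. Therefore
\[
\mu(\zeta)\leq2^{-k}\omega_k\,\beta(\mu).
\]
Fix $a<a'<1/4$. For large $k$, Theorem~\ref{thm:decomp} gives a relation $P_S=\sum\alpha_r\zeta_r$ between simple $k$-vectors in $\ell_\infty(S)$ with
\begin{equation}\label{eq:cheap}
\sum_r|\alpha_r|\,\mu(\zeta_r)\leq\beta(\mu)\,2^{-k}\omega_k\,k^{k/2}(\log k)^{-a'k}.
\end{equation}
It remains to choose $S$ so that $\mu(P_S)$ is large.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S$ be a finite $\frac12$-net in the unit sphere and let $X:=\ell_\infty(S)$. Then $\|\sum z_ix_i\|_\infty\geq|z|/2$ for all $z\in\R^k$. By monotonicity and the Euclidean normalization, $\mu(P_S)\geq2^{-k}$. Since $\omega_k\leq(2\pi e/k)^{k/2}$, we obtain from \eqref{eq:cheap}
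\[
\sum_r|\alpha_r|\,\mu(\zeta_r)\leq\beta(\mu)\Big(\frac{\sqrt{2\pi e}}{(\log k)^{a'}}\Big)^k\mu(P_S)<\beta(\mu)(\log k)^{-ak}\mu(P_S),
\]
provided that $k$ is large in terms of $a$. Proposition~\ref{prop:realize} yields the currents $T_n$. If $\mu$ is lower semicontinuous, then $\M_\mu(Q\cur D)\leq\liminf\M_\mu(T_n)$, and hence $\beta(\mu)\geq(\log k)^{ak}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:special}]
Take $S:=k^{-1/2}\{-1,1\}^k$. Then $\ell_\infty(S)=\ell_\infty^{2^k}$ and $\|\sum z_ix_i\|_\infty=k^{-1/2}\|z\|_1$. In the coordinates $z$, the unit ball of the span of the $x_i$ has Lebesgue measure $2^kk^{k/2}/k!$. Thus
\[
\hm(P_S)=2^{-k}\omega_k\,k!\,k^{-k/2}.
\]
For Hausdorff measure, the right-hand side of \eqref{eq:cheap} is therefore equal to
\[
\frac{k^k}{k!}(\log k)^{-a'k}\,\hm(P_S).
\]
As $k^k/k!\leq e^k$, this is smaller than $(\log k)^{-ak}\hm(P_S)$ for large $k$. We conclude by Proposition~\ref{prop:realize}.
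\end{proof}

\section{The upper bound}

Let $V$ be a $k$-dimensional normed space and let $\xi$ be a standard Gaussian vector in $\R^k$. Among the linear maps $u\colon\R^k\to V$ with $\E\|u\xi\|^2\leq k$, choose one which maximizes $|\det u|$. Let $\mu^\ell_V$ be the image of Lebesgue measure under $u$. This is the volume associated with the $\ell$-ellipsoid of $V$, see \cite{Lewis,Pisier}. It is monotone under linear $1$-Lipschitz maps. It equals Lebesgue measure on Euclidean spaces by the inequality of arithmetic and geometric means. Hence $\mu^\ell$ is a $k$-volume.

\begin{prop}\label{prop:calib}
Let $X$ be a finite-dimensional normed space and $V\subset X$ a $k$-dimensional subspace. There is $\omega\in\Lambda^kX^*$ such that $|\omega(\zeta)|\leq\mu^\ell(\zeta)$ for every simple $k$-vector $\zeta$, with equality on $\Lambda^kV$.
\end{prop}

\begin{proof}
The argument is the usual trace duality. Let $u\colon\R^k\to V$ be a maximizer as above. It is invertible, and $\E\|u\xi\|^2=k$. Almost surely, the function $\frac12\|\cdot\|^2$ on $V$ is differentiable at $u\xi$. Its derivative $f_\xi\in V^*$ satisfies $\|f_\xi\|=\|u\xi\|$ and $f_\xi(u\xi)=\|u\xi\|^2$. By dominated convergence and the Lagrange multiplier rule,
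\[
\E f_\xi(w\xi)=\tr(u^{-1}w)\qquad\text{for all linear }w\colon\R^k\to V.
\]
The multiplier equals one, as the choice $w=u$ shows.

Extend $f_\xi$ to $X$ with the same norm. This can be done measurably, for example by taking the norm preserving extension which is shortest in an auxiliary Euclidean structure. Define $A\colon X\to\R^k$ by $Ax:=\E[f_\xi(x)\xi]$. Then $\tr(Aw)=\E f_\xi(w\xi)$ for every linear $w\colon\R^k\to X$. In particular $A|_V=u^{-1}$.

Suppose that $\E\|w\xi\|^2\leq k$. By the Cauchy--Schwarz inequality, $\tr(AwO)\leq k$ for every orthogonal matrix $O$. The singular values of $Aw$ thus sum to at most $k$, and so $|\det Aw|\leq1$. It follows that the pull-back $\omega$ of the standard volume form under $A$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $K$ be the compact convex set of all $\omega\in\Lambda^kX^*$ which are bounded by $\mu^\ell$ on simple $k$-vectors. By Proposition~\ref{prop:calib}, $\mu^\ell(\zeta)=\max_{\omega\in K}\omega(\zeta)$ for simple $\zeta$. Hence $\M_{\mu^\ell}(T)$ is the supremum of $T(\omega)$ over all smooth compactly supported forms $\omega$ with values in $K$. It is therefore lower semicontinuous under weak convergence, and in particular under flat convergence.

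To compare $\mu^\ell$ with $\hm^k$, fix a Euclidean structure on $V$. Let $\mathcal L$ be its Lebesgue measure and $\sigma$ the uniform probability measure on its unit sphere. Let $B_V$ be the unit ball of the norm, and put
\[
M:=\Big(\int\|x\|^2\,d\sigma\Big)^{1/2},\qquad M^*:=\int\|x\|_*\,d\sigma,
\]
where $\|\cdot\|_*$ is the dual norm. We have $\hm^k=\omega_k\,\mathcal L/\mathcal L(B_V)$.

If the Euclidean structure is the one induced by a maximizer $u$, then $M=1$ and $\mathcal L=\mu^\ell_V$. Polar coordinates and Jensen's inequality give
\[
\mathcal L(B_V)=\omega_k\int\|x\|^{-k}\,d\sigma\geq\omega_k.
\]
Hence $\hm^k\leq\mu^\ell_V$.

For an arbitrary Euclidean structure, $M^{-1}$ times an isometry from $\R^k$ is admissible in the definition of $\mu_V^\ell$. Thus $\mu^\ell_V\leq M^k\mathcal L$. Urysohn's inequality gives $\mathcal L(B_V)\leq\omega_k(M^*)^k$. It follows that $\mu^\ell_V\leq(MM^*)^k\hm^k$. By the theorem of Figiel--Tomczak-Jaegermann and Pisier, see \cite{FTJ} and \cite[Chapter 3]{Pisier}, every normed space of dimension $k\geq2$ has a Euclidean structure with $MM^*\leq C\log k$. This completes the proof.
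\end{proof}

\end{document}
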